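\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
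\newcommand{\vep}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}

\title{Entropy and finiteness of pseudo-hyperbolic quasi attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study attracting regions in which a uniformly contracted bundle is dominated by a volume
expanded bundle of any dimension. For a $C^1$ open and dense set of diffeomorphisms, such a
region contains finitely many quasi attractors, and each contains a hyperbolic periodic orbit.
Generically they are homoclinic classes. Homoclinic tangencies are allowed, and no direction is
assumed to be expanded. The main tool is the entropy along the contracted bundle.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

The Lorenz attractor remains chaotic under perturbation although it is not uniformly hyperbolic.
The reason is a dominated splitting $E\oplus F$ in which $E$ is contracted and area grows in $F$.
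J.~Yang~\cite{Y14} showed that entropy gives access to this structure in any dimension. He proved
that a Lorenz-like class has positive entropy, contains a homoclinic class and is generically an
attractor, and he deduced that generic star flows have finitely many attractors. His argument
rests on two facts. Volume growth along $F$ forces entropy. The expansion of \emph{every}
two-plane in $F$ then makes the resulting measures hyperbolic.

Turaev and Shilnikov~\cite{TS98,TS08} observed that volume growth alone excludes sinks, and
proposed it as the defining property of a strange attractor. Throughout, $M$ is a closed manifold
of dimension $d$.

\begin{definition}
A compact invariant set $\Lambda$ of $f\in\Diff^1(M)$ is \emph{pseudo-hyperbolic} if it has a
dominated splitting $T_\Lambda M=E\oplus F$ and there are $C,\lambda>0$ with
\[
\|Df^n|_{E(x)}\|\le Ce^{-\lambda n},\qquad |\det Df^n|_{F(x)}|\ge C^{-1}e^{\lambda n}
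\qquad(x\in\Lambda,\ n\ge0).
\]
An open set $U$ is \emph{trapping} if $f(\overline U)\subset U$. We write $\cP(U)$ for the open set
of diffeomorphisms for which $U$ is trapping and $\bigcap_{n\ge0}f^n(U)$ is pseudo-hyperbolic.
A \emph{quasi attractor} is a chain recurrence class with a basis of trapping neighborhoods.
\end{definition}

Examples are the time-one maps of Lorenz-like attractors and of the wild spiral
attractor~\cite{TS98}, together with their small perturbations, such as periodically forced
Lorenz attractors~\cite{TS08}. See also~\cite{GKT}. Nothing is assumed about individual vectors of
$F$, so homoclinic tangencies and zero exponents may occur. The basic questions are whether the
quasi attractors are finite in number, in the spirit of Palis's conjecture, and whether they
contain periodic orbits at all. For general $C^1$ generic diffeomorphisms both answers are
negative~\cite{BD}. We show that volume expansion makes both answers positive.

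\begin{main}\label{A}
Every $f$ in an open and dense subset of $\cP(U)$ has a neighborhood $\cV$ and hyperbolic periodic
orbits $p_1,\dots,p_q$ with the following property. For every $g\in\cV$, the quasi attractors of
$g$ in $U$ are exactly the chain recurrence classes of the continuations of $p_1,\dots,p_q$.
Moreover, Lebesgue almost every orbit of $g$ in $U$ enters a trapping region which contains only
one quasi attractor.
\end{main}

\begin{maincor}\label{B}
For a $C^1$ generic diffeomorphism, every pseudo-hyperbolic quasi attractor is a homoclinic class
and has a neighborhood which meets no other quasi attractor. If such a diffeomorphism belongs to
$\cP(U)$, the basins of finitely many homoclinic classes cover a residual subset of $U$.
\end{maincor}

Earlier results of this kind use either sectional expansion or one-dimensional center bundles.
For the first hypothesis see~\cite{Y14} and the recent work~\cite{LPYYZ}. Crovisier, Potrie and
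Sambarino~\cite{CPS} proved generic finiteness of quasi attractors for splittings
$E^s\oplus E^c\oplus E^u$ with $\dim E^c=1$; see also~\cite{CP}. Far from homoclinic tangencies,
generic quasi attractors are homoclinic classes~\cite{Y07,GYZ}, and further results in that
setting are announced in~\cite{YY}. Potrie~\cite{P} obtained volume expanded bundles on generic
quasi attractors in dimension three. For smooth volume expanding \emph{endomorphisms}, Tsujii
developed transversality conditions which give finitely many physical measures~\cite{T05,T23}.
To our knowledge Theorem~\ref{A} is new already for $d=3$ and $\dim F=2$.

\begin{remark}
We treat diffeomorphisms only. The analogous statement in the space of vector fields with
singularities is not proved here. We also do not claim that the quasi attractors are isolated
from saddle classes.
\end{remark}

The proof keeps the first half of the argument of~\cite{Y14} and replaces the second. Volume
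growth forces many pieces of an $F$-disk to cross a single stable leaf. Hence every quasi
attractor carries a measure whose entropy \emph{along $E$} is at least its volume exponent along
$F$. We call these measures states. We then add a random perturbation at a very small scale. The
different pasts of one stable leaf meet independent noise, so every state of the perturbed map
must have the statistics of a Markov chain. This allows us to change the Lyapunov exponents of all
states at once, although we do not know where they lie. We equalize the exponents inside each
dominated block and move them away from zero. An induction on the dominated splitting gives
finiteness.

Several ingredients are borrowed. The entropy along $E$ is a version of Ruelle's folding
entropy~\cite{R} and of the partial entropy of~\cite{LY}, whose semicontinuity was proved
in~\cite{Y21}. Entropy inequalities for limits of Lebesgue typical orbits appear
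in~\cite{CCE,CYZ}. Random translations and counting of tuples of branches go back
to~\cite{JPS,T05}. The two perturbations of the derivative come from conservative dynamics: one
from Bochi--Viana and Avila--Bochi~\cite{BV,AB}, the other from Shub--Wilkinson and
Baraviera--Bonatti~\cite{SW,BB}.

Section~\ref{s.pre} introduces states and three perturbation results. Section~\ref{s.main} deduces
the main theorems from them. They are proved in Sections~\ref{s.random} and~\ref{s.exp}.

\section{Preliminary}\label{s.pre}

Measures are invariant Borel probabilities. We write $\Inv_gZ$ for the maximal invariant set in
$Z$, $y_t$ for the orbit of $y$, and $S_n\varphi$ for Birkhoff sums. Orbits and sums always refer
to the map being iterated. The letter $C$ denotes constants which may change.

\subsection{Dominated splitting}
Theorem~\ref{A} is local, so we fix $f_0\in\cP(U)$ and put $k=\dim F$. We replace $U$ by a forward
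iterate and use an adapted metric~\cite{G}. Then there are narrow $E$ and $F$ cones on a
neighborhood of $\overline U$, a $C^1$ neighborhood $\cU\subset\cP(U)$ of $f_0$, constants
$\gamma,\lambda,r_0>0$, $L>1$, and a continuous positive function $\kappa\le e^{-\gamma}$ such that
the following standard facts hold for $g\in\cU$. A disk is \emph{flat} if it is affine in a chart
of a fixed atlas.

\begin{itemize}
\item[(D1)] The maps $g^{\pm1}$ are $L$-Lipschitz. The $F$ cone is forward invariant and the $E$
cone is backward invariant. Within distance $r_0$ of $x$, vectors of the $F$ cone are stretched by
at least $e^\gamma\kappa(x)$, and vectors sent into the $E$ cone by at most $\kappa(x)$.
\item[(D2)] Two points at distance at most $r_0$ form an \emph{$E$-pair} or an \emph{$F$-pair} if
their difference lies in the corresponding cone. Distinct points cannot form both. The statements
of (D1) hold for pairs as long as they stay $r_0$-close.
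\item[(D3)] If $X$ lies in a flat $F$-disk and $X,\dots,g^nX$ have diameter at most $r_0$, then
$g^nX$ consists of $F$-pairs and has $k$-volume at most $C(\operatorname{diam}g^nX)^k$. This is the
volume lemma of~\cite{Y14}. It also holds for compositions of different maps, and for the cone of
any other dominating bundle.
\item[(D4)] The stable bundle $E_g$ is defined on $\overline U$. Let $J_g$ be the Jacobian of $Dg$
on $TM/E_g$. It is continuous in the map and in the point. The Jacobian of $Dg^n$ on a $k$-plane
in the $F$ cone is $e^{S_n\log J_g}$ up to a bounded factor. For $f,g\in\cU$ we have
$S_n\log J_f\ge\lambda n-C$ along the orbits of $g$.
\end{itemize}

We write $g_j\wto f$ if $g_j\in\cU$, $g_j\to f$ uniformly, and for each $\theta>0$ there is
$C_\theta$ such that, for all large $j$, all $n$, and all $k$-planes $V$ in the $F$ cone at any $y$,
\begin{equation}\label{e.weak}
|\log\Jac(Dg_j^n|_V)-S_n\log J_f(y)|\le\theta n+C_\theta .
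\end{equation}
Convergence in the $C^1$ topology implies this weak convergence.

\subsection{Entropy}
Put $r=r_0/10$. A set is \emph{stable} for $g$ if its diameter is at most $r/2$ and any two of its
points form an $E$-pair at all times $t\ge0$. A set is \emph{$N$-separated} if any two of its
points are at distance at least $r$ at some time $0\le t\le N$. For continuous $\Phi$ let
\[
Q_N(g,\Phi)=\sup\Big\{\sum_{y\in Y}e^{\Phi(y)}:\ Y\subset\overline U\text{ is $N$-separated and
$g^NY$ is stable}\Big\}.
\]
Fix $C_0$ such that every set of diameter at most $r_0$ is a union of $C_0$ sets of diameter at
most $r/2$.

\begin{lemma}\label{l.sub}
We have $Q_{n+N}(g,\Psi+\Phi\circ g^n)\le C_0\,Q_n(g,\Psi)\,Q_N(g,\Phi)$. Moreover $Q_N(\cdot,\Phi)$
is upper semicontinuous on $\cU$ for the $C^0$ topology.
\end{lemma}

\begin{proof}
Let $Y$ be as in the definition of $Q_{n+N}$. Choose a point of $g^nY$ which maximizes $\Phi$. Put
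in its class all points of $g^nY$ staying at distance less than $r$ from it up to time $N$. Remove
the class and repeat. The chosen points are $N$-separated. By (D2), each class is a union of $C_0$
stable sets. The preimage of each of these under $g^n$ is $n$-separated. This gives the
inequality. For the second claim, note that $N$-separated sets have bounded cardinality and that
both conditions on $Y$ are closed.
\end{proof}

A \emph{test} for $g$ is a pair $(N,\Phi)$ with $C_0Q_N(g,\Phi)<1$. For a measure $\nu$ in $U$ set
\[
h^s_g(\nu)=\inf_{\text{tests}}\Big(-\frac1N\int\Phi\,d\nu\Big),\qquad
\lambda_g(\nu)=\int\log J_g\,d\nu .
\]
Set also $P(g)=\inf_N\frac1N\log\big(C_0Q_N(g,-S_N\log J_g)\big)$, which is upper semicontinuous in
the $C^1$ topology.

\begin{definition}
The measure $\nu$ is a \emph{state} of $g$ if $h^s_g(\nu)\ge\lambda_g(\nu)$. The set of states is
$\cG(g)$.
\end{definition}

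\begin{lemma}\label{l.states}
\begin{itemize}
\item[(a)] If $g_j\wto f$, every limit of measures $\nu_j\in\cG(g_j)$ belongs to $\cG(f)$.
\item[(b)] We have $h^s_g\le\lambda_g+P(g)$. If $P(g)=0$, almost every ergodic component of a state
is a state, and states give zero mass to periodic points.
\item[(c)] For Lebesgue almost every $y\in U$, all limits of the empirical measures of $y$ are
states. Hence every quasi attractor in $U$ carries a state, and $P(g)\ge0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) A test for $f$ is a test for $g_j$ when $j$ is large. By~\eqref{e.weak},
$\lambda_{g_j}(\nu_j)$ converges to the value of $\lambda_f$ at the limit.

(b) For the inequality, subtract a constant from $-S_N\log J_g$ to make it a test. The function
$h^s_g$ is concave and upper semicontinuous. Tests can be concatenated by Lemma~\ref{l.sub}, so two
tests may be given a common, arbitrarily large length. Then $\max(\Phi_1,\Phi_2)-\log2$ is a test
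too. Hence $h^s_g$ is affine, and it is the integral of its values on the ergodic components. This
proves the claim on components. For an orbit of period $m$, take $\Phi=-\log(2C_0m)$ very near the
orbit and very negative elsewhere. Letting $N\to\infty$ shows that $h^s_g$ vanishes there, while
$\lambda_g\ge\lambda$.

(c) Let $(N,\Phi)$ be a test. By compactness there is $q$ such that $C_0Q_N<1$ remains true when
stable sets are only required to consist of $E$-pairs for $q$ iterates. Lemma~\ref{l.sub} holds for
these larger sums as well. Let $D$ be a flat $F$-disk and $W$ a flat $E$-disk, both small. By (D2)
the set $D\cap g^{-n}W$ is $n$-separated. Fix $0\le i<N$ and put
$\Psi_n(y)=\sum_{j<n/N}\Phi(y_{i+jN})$. The last $q$ iterates cost only a constant, so
$\sum_{y\in D\cap g^{-n}W}e^{\Psi_n(y)}\le C$. Integrate over parallel disks $W$ and use the area
formula:
\[
\int_D\exp(S_n\log J_g+\Psi_n)\le C .
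\]
By Borel--Cantelli, $\limsup\frac1n(S_n\log J_g+\Psi_n)\le0$ almost everywhere. Averaging over $i$
gives $\lambda_g(\nu)\le-\frac1N\int\Phi\,d\nu$ for every limit measure $\nu$. Countably many tests
suffice. For a quasi attractor, take states in shrinking trapping neighborhoods and use (a).
\end{proof}

A family $\cK(g)\subset\cG(g)$, defined for $g$ in an open set, is \emph{admissible} if it has
closed graph and the following holds whenever $P(f)=0$. The set $\cK(f)$ contains almost all
ergodic components of its elements, and all limits of $\nu_j\in\cK(g_j)$ with $g_j\wto f$. For
compact $Z$, the subfamily $\cK_Z$ of measures supported in $Z$ is again admissible. By
Lemma~\ref{l.states}, $\cG$ is admissible.

\subsection{Ergodic theory}
We use three known results. The \emph{index} is the unstable dimension.
\begin{itemize}
\item[(E1)] Let $\nu$ be an ergodic hyperbolic measure whose stable and unstable spaces extend to a
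dominated splitting over $\supp\nu$. Then almost every $x$ is a limit of hyperbolic periodic points
of the same index, whose local stable manifolds have uniform size and whose orbits converge to
$\nu$ in the weak-$*$ topology~\cite{C,ABC}.
\item[(E2)] Let $g$ be $C^2$ and $\nu$ ergodic, with entropy at least the sum of its positive
exponents. Then $\nu$ is an SRB measure: its conditional measures on unstable manifolds are
equivalent to Lebesgue measure, and $\supp\nu$ contains almost every unstable
manifold~\cite{LY}.
\item[(E3)] Write $\gap_j(A)=\log(\sigma_j/\sigma_{j+1})$, where $\sigma_1\ge\sigma_2\ge\cdots$ are
the singular values of $A$. If $\gap_j(Df^N|_H)\ge\eta N$ on a compact invariant set, for some
$\eta>0$ and all large $N$, then the continuous invariant bundle $H$ has a dominated splitting
there whose dominating bundle has dimension $j$~\cite{BG}.
\end{itemize}

Suppose that $\Inv_gZ$ has a uniformly dominated splitting $E'\oplus G$ for all $g$ in an open set
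$\cV$. A continuous function $\psi$ and a number $a>0$ are \emph{adapted} if
\[
\log\mathbf m(Dg^n|_G)\ge S_n\psi-an/2-C
\]
on these sets, where $\mathbf m$ is the conorm. Consider a compact set of $f$-invariant measures on
a compact invariant set $S$ with such a splitting, and suppose their exponents along $G$ are at
least some positive constant. Approximating $\frac1N\log\mathbf m(Df^N|_G)$ for large $N$, we get an
adapted pair with $\int\psi>2a$ for all these measures, on small neighborhoods $Z$ of $S$ and $\cV$
of $f$. Define
\[
\tau_g(x)=\sup_{n\ge0}\sum_{i=1}^n\big(a-\psi(g^{-i}x)\big).
\]
If $\tau_g(x)<1$, the unstable set of $x$ contains a disk centered at $x$, tangent to the $G$ cone,
of a uniform radius $r_1$. We say that $\nu$ \emph{visits} an open set $O$ if
$\nu\{x\in O:\tau_g(x)<1\}>0$.

\begin{lemma}\label{l.visit}
Let $g_j\to f$ uniformly, and let measures $\nu_j$ of $g_j$ in $Z$ converge to $\nu$. Suppose that
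$\int\psi>2a$ for almost all ergodic components of $\nu$. If $\nu$ visits $O$, so does $\nu_j$ for
large $j$.
\end{lemma}

\begin{proof}
Given $\delta>0$, choose $N$ such that the closed set where
$\sum_{i=1}^N\psi\circ f^{-i}\le\frac32aN$ has $\nu$-measure less than $\delta$. Then
$X_j=\{\sum_{i=1}^N\psi\circ g_j^{-i}\le\frac54aN\}$ has $\nu_j$-measure less than $\delta$ for large
$j$. A backward segment of length $n\ge n_0(N)$ with $\psi$-average below $a$ spends a proportion
$c$ of its time in $X_j$, where $c>0$ depends only on $a$ and $\psi$. By the maximal inequality,
outside a set of $\nu_j$-measure $\delta/c$ the supremum defining $\tau_{g_j}$ is attained with
$n\le n_0$. This truncated supremum is continuous in the map and the point. Hence
\[
\liminf_j\nu_j\{x\in O:\tau_{g_j}<1\}\ge\nu\{x\in O:\tau_f<1\}-\delta/c.\qedhere
\]
\end{proof}

Suppose now that $\int\psi>2a$ for all elements of $\cG_Z(g)$, $g\in\cV$. Let $\cN(g)$ consist of
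the limits of states $\nu_j\in\cG_Z(g_j)$ which do not visit $O$, where $g_j\to g$ in the $C^1$
topology. By Lemma~\ref{l.visit}, if $P(g)=0$ then $\cN(g)$ is exactly the set of states in $Z$ which
do not visit $O$, and the family $\cN$ is admissible.

\subsection{Perturbations of states}\label{ss.pert}
The first result is proved in Section~\ref{s.random}.

\begin{proposition}\label{p.generic}
Every $g$ in a $C^2$ residual subset of $\cU\cap\Diff^2(M)$ satisfies $P(g)=0$. Moreover, if
$\nu\in\cG(g)$ is ergodic and $E'\oplus G$ is a dominated splitting over $\supp\nu$ with
$G\subset F$, then $h_\nu(g)\ge\int\log|\det Dg|_G|\,d\nu$.
\end{proposition}

As $P\ge0$ is upper semicontinuous, it follows that $P=0$ on a $C^1$ residual subset of $\cU$.

Let $I\subset\{1,\dots,k-1\}$. A compact invariant set is \emph{$I$-dominated} if $F$ has over it a
dominated splitting into \emph{blocks} $F_1\oplus\dots\oplus F_s$, ordered from the most to the
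least expanded, where the proper partial sums $F_1\oplus\dots\oplus F_b$ have exactly the dimensions
in $I$. Fix a compact set $V$ and an open set $\cV\subset\cU$ such that $\Inv_gV$ is uniformly
$I$-dominated for $g\in\cV$. Let $a_b(g,\nu)$ be the mean exponent of $\nu$ on $F_b$. It is
continuous, and $a_1>a_2>\cdots$ with $a_1\ge\lambda/k$.

For a linear map $A$ in dimension $e$ put $\ell_j(A)=\log\|\wedge^jA\|$ and
\[
\Delta(A)=\sum_{j=1}^{e-1}\Big(\ell_j(A)-\frac je\ell_e(A)\Big)
=\sum_{j=1}^{e-1}\frac{j(e-j)}2\gap_j(A).
\]
This quantity is subadditive. For a block $H$ of dimension $e$ let
$\Delta_H(g,\nu)=\inf_N\frac1N\int\Delta(Dg^N|_H)\,d\nu$. It is upper semicontinuous, and vanishes
exactly when almost every point has a single exponent on $H$. Given $N_0$ and $\eta_0$, call an orbit
segment of length $N\ge N_0$ \emph{$j$-weak} if $\gap_j(Dg^N|_H)<\eta_0N$. Let $\cW_j(g)$ be the
relatively open subset of $\Inv_gV$ where such a segment starts. We say that $g$ is \emph{weak on
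$Z$} if every element of $\cG_Z(g)$ charges every $\cW_j(g)$, $1\le j<e$. This condition is open.

The next two results are proved in Section~\ref{s.exp}. In both, $f\in\cV$, $P(f)=0$, $Z\subset V$ is
compact and $\vep>0$ is small. The maps $g_j$ are $\vep$-close to $f$ in the $C^1$ topology, satisfy
$g_j\wto f$, and converge to $f$ in the $C^1$ topology outside any neighborhood of $\Inv_fZ$.

\begin{proposition}\label{p.equal}
There is $c_0>0$ depending only on $d$, and for each $\vep$ there are $N_0,\eta_0$ independent of $f$
and $Z$, such that the following holds. If $f$ is weak on $Z$ and $\delta>0$, there are maps $g_j$
which are weak on $Z$ and satisfy
\[
\max_{\cG_Z(g_j)}\Delta_H\le(1-c_0)\max_{\cG_Z(f)}\Delta_H+\delta .
\]
\end{proposition}

\begin{proposition}\label{p.drift}
Let $b\ge2$. There is $c>0$, depending on $\vep$ and $f$ but not on $Z$, and there are maps $g_j$ such
that $\liminf a_b(g_j,\nu_j)\ge a_b(f,\nu)+c$ whenever $\nu_j\in\cG_Z(g_j)$ converge to $\nu$ along a
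subsequence.
\end{proposition}

Finally we recall the generic properties that we need~\cite{BC,CMP,ABCDW,MP}. For $C^1$ generic $f$:
\begin{itemize}
\item[(G1)] The chain recurrence class of a periodic orbit is its homoclinic class. The closure of
its unstable manifold is Lyapunov stable. A transitive Lyapunov stable set is a quasi attractor.
\item[(G2)] If periodic orbits $p,q$ lie in one class and the index of $q$ is at least that of $p$,
then $W^u(q)$ meets $W^s(p)$ transversally.
\item[(G3)] The $\omega$-limit set of a generic point is a quasi attractor.
\end{itemize}

\section{Finiteness of quasi attractors}\label{s.main}

A trapping set $T$ with $\overline T\subset U$ is a \emph{good trap} for $f$ if there is a hyperbolic
periodic orbit $p\subset T$ such that, for all $g$ near $f$, every quasi attractor of $g$ in $T$
contains the continuation $p_g$. A good trap remains good for any map which is $C^1$ close to $f$ on
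a neighborhood of $\overline T$. Indeed, such a map agrees near $\overline T$ with one that is close
to $f$ everywhere.

\begin{theorem}\label{t.good}
For generic $f\in\cU$, every ergodic state charges a good trap.
\end{theorem}

\subsection{Proof of Theorem~\ref{A} and Corollary~\ref{B}}
Let $f$ be as in Theorem~\ref{t.good}, with $P(f)=0$. Then every state charges a good trap. By
compactness there is a finite union $T$ of good traps which is charged by all states of $f$, and
hence by all states of nearby maps $g$. By Lemma~\ref{l.states}(c), every quasi attractor of $g$ in
$U$ meets one of these traps. It therefore lies in that trap and contains the corresponding $p_g$.
Conversely, each trap contains a quasi attractor. By the same lemma almost every orbit enters $T$.
This proves Theorem~\ref{A}.

A pseudo-hyperbolic quasi attractor of $f$ has a neighborhood $U$ with $f\in\cP(U)$, which can be
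taken from a fixed countable family. Corollary~\ref{B} now follows from (G1) and (G3). \qed

\subsection{Proof of Theorem~\ref{t.good}}
We take the compact sets $V,Z$, the open sets $\cV,O$, the pairs $(\psi,a)$ and the continuations of
periodic orbits from fixed countable families, large enough to approximate any choice. A generic
$f$ satisfies $P(f)=0$, (G1) and (G2). It is a continuity point of all the resulting upper
semicontinuous families $\cG_Z$ and $\cN_Z$. It also avoids the boundaries of the countably many open
sets $\cO$ defined below. So, to prove that $f\in\cO$, it suffices to approximate $f$ by elements of
$\cO$.

\begin{lemma}\label{l.srb}
Let $f$ be generic and let $\cK$ be $\cG$ or one of the families $\cN$. Let $\nu\in\cK(f)$ be a
measure as in \emph{(E1)}. Then there is a periodic orbit $q$ of the same index, as close to $\nu$ as
we wish, such that:
\begin{itemize}
\item[(a)] $\supp\nu=\overline{W^u(q)}$, and this set is a quasi attractor;
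\item[(b)] arbitrarily near $f$ there is a $C^2$ map $g$ with $P(g)=0$ and an ergodic SRB measure in
$\cK(g)$, near $\nu$, almost all of whose unstable manifolds meet $W^s(q_g)$ transversally.
\end{itemize}
\end{lemma}

\begin{proof}
Let $G$ be the unstable bundle of $\nu$. Choose an adapted pair $(\psi',a')$ with
$\int\psi'\,d\nu>2a'$. By the maximal inequality, $\tau_f<1$ on a set of positive measure. By (E1)
there are a ball $O'$ visited by $\nu$ and a periodic orbit $q$ such that every disk of radius $r_1$
tangent to the $G$ cone and centered in $O'$ crosses $W^s_{loc}(q_g)$, for all $g$ near $f$.

Let $Z'$ be a small neighborhood of $\supp\nu$, and let $g\to f$ through the residual set of
Proposition~\ref{p.generic}. By continuity of $\cK_{Z'}$ at $f$, there are $\nu_g\in\cK_{Z'}(g)$
converging to $\nu$. As $\nu$ is ergodic, most ergodic components of $\nu_g$ are close to $\nu$, so
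we may take $\nu_g$ ergodic. By semicontinuity of extremal exponents, the positive exponents of
$\nu_g$ are exactly those along $G$. Proposition~\ref{p.generic} and (E2) show that $\nu_g$ is SRB. By
Lemma~\ref{l.visit} it visits $O'$. This gives (b).

By (E2) and the inclination lemma, $W^u(q_g)\subset\supp\nu_g\subset Z'$. Letting $g\to f$ and then
shrinking $Z'$, we get $W^u(q)\subset\supp\nu$. The set $\supp\nu$ is transitive and
$\overline{W^u(q)}$ is Lyapunov stable, so they coincide. Now (G1) gives (a).
\end{proof}

We prove Theorem~\ref{t.good} for ergodic states with $I$-dominated support, by descending induction
on $I$. The case $I=\emptyset$ is the theorem. Fix $I$ and assume the claim for all strictly larger
sets. Take $V$ and $\cV$ as in Subsection~\ref{ss.pert}. For $f\in\cV$ put
\[
\cK^\infty(f)=\bigcap_T\cG_{V\setminus T}(f),
\]
where $T$ runs over the finite unions of good traps. We must show that $\cK^\infty(f)$ is empty for
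generic $f$. Note that $\Inv_f(V\setminus T)$ is disjoint from $\overline T$. Hence the perturbations
of Propositions~\ref{p.equal} and~\ref{p.drift}, applied with $Z=V\setminus T$, keep these traps good.

\smallskip
\noindent\emph{Step 1: generically, $\Delta_H=0$ on $\cK^\infty(f)$ for each block $H$.}
For rational $\eta>0$, let $\cO$ be the open set of $g\in\cV$ having a finite union $T$ of good traps
with $\Delta_H<\eta$ on $\cG_{V\setminus T}(g)$. We show that $\cO$ is dense.

Let $f$ be generic and $\vep>0$. Choose $m$ with $(1-c_0)^m\sup\Delta_H<\eta/2$. Take $N_0,\eta_0$ from
Proposition~\ref{p.equal} for the size $\vep/2m$. The states in $V$ which fail to charge some
$\cW_j(f)$ form a compact set. By (E3) their supports are dominated for a set larger than $I$, so by
induction each of them charges a good trap. Thus a finite union $T$ of good traps is charged by all
of them, and $f$ is weak on $V\setminus T$. Apply Proposition~\ref{p.equal} $m$ times with small
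$\delta$. After each application restore $P=0$ by an arbitrarily small perturbation, which is allowed
because the conclusions are open. The resulting map lies in $\cO$ and is $\vep$-close to $f$.

\smallskip
\noindent\emph{Step 2: a hyperbolic state.}
Suppose that $f$ is generic and $\cK^\infty(f)\ne\emptyset$. We claim that
$\min_{\cK^\infty(f)}a_b\neq0$ for every $b$. This is clear for $b=1$. For $b\ge2$, let $\cO$ be the open
set of $g$ having a finite union $T$ of good traps with $a_b>0$ on $\cG_{V\setminus T}(g)$. Suppose the
minimum is zero. Given $\vep$, take $c$ from Proposition~\ref{p.drift}. By compactness there is $T$
with $a_b>-c/2$ on $\cG_{V\setminus T}(f)$. The proposition gives an element of $\cO$ which is
$\vep$-close to $f$. Hence $f\in\cO$, a contradiction.

Let $b$ be the largest integer for which the minimum is positive, and put
$G=F_1\oplus\dots\oplus F_b$. By Step~1, all exponents along $G$ of all measures in $\cK^\infty(f)$ are
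at least a positive constant. If $b<s$, some ergodic $\nu_0\in\cK^\infty(f)$ has $a_{b+1}<0$, so all its
other exponents are negative. If $b=s$, take any ergodic $\nu_0\in\cK^\infty(f)$. In both cases $\nu_0$
is as in (E1), with unstable bundle $G$. Put $S=\supp\nu_0$. This set meets no good trap, so
$\cG_S(f)\subset\cK^\infty(f)$.

\smallskip
\noindent\emph{Step 3: $S$ lies in a good trap.}
This contradiction will complete the induction. Choose an $I$-dominated neighborhood $Z$ of $S$ and an
adapted pair $(\psi,a)$ for $G$ with $\int\psi>2a$ on $\cG_Z(g)$, for all $g$ near $f$. By
Lemma~\ref{l.srb}, $S$ is a quasi attractor and contains a periodic orbit $p$ of index $\dim G$ on which
$\psi$ has average greater than $a$. Some point $x$ of this orbit has $\tau_f(x)=0$. Let $O$ be a ball
around $x$, so small that disks of radius $r_1$ tangent to the $G$ cone and centered in $O$ cross
$W^s_{loc}(p_g)$. Let $\cN$ be the corresponding family. If a state on a quasi attractor of $g$ visits
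$O$, this quasi attractor contains such a disk, and so contains $p_g$.

If $\cN_S(f)=\emptyset$, there is a trapping neighborhood $T$ of $S$ with
$\cN_{\overline T}(g)=\emptyset$ for all $g$ near $f$. Then $T$ is a good trap, as required.

Suppose instead that $\cN_S(f)\neq\emptyset$. We repeat Step~2 for this set. For each $b'\ge2$ let $\cO$
now be the open set of $g$ having a trapping set $T$ with $p_g\subset T\subset\overline T\subset Z$ and
$a_{b'}>0$ on $\cN_{\overline T}(g)$. Suppose that $\min_{\cN_S(f)}a_{b'}=0$. We choose a trapping
neighborhood $T$ of $S$ with $a_{b'}>-c/2$ on $\cN_{\overline T}(f)$ and apply
Proposition~\ref{p.drift}. Since $g_j\to f$ uniformly, $T$ stays trapping and contains $p_{g_j}$. So $f$
is a limit of elements of $\cO$, and $f\in\cO$. A trapping set containing $p$ contains $S$, and we have
a contradiction. Thus none of these minima vanishes. As in Step~2, we find an ergodic
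$\nu_1\in\cN_S(f)$ as in (E1). Its index is at least $\dim G$.

Apply Lemma~\ref{l.srb} to $\nu_1$ and $\cN$. The periodic orbit $q$ lies in $S$, so by (G2) $W^u(q)$
meets $W^s(p)$ transversally. We obtain $g$ near $f$ and an SRB measure $\mu\in\cN(g)$ whose typical
unstable manifold meets $W^s(q_g)$ transversally, and hence meets $W^s(p_g)$. The function $\tau_g$ is
bounded on compact parts of this manifold, because $\int\psi\,d\mu>a$. Moreover
\[
\tau_g(gy)=\max\{0,\ \tau_g(y)+a-\psi(y)\}.
\]
Points of the manifold close to $W^s(p_g)$ follow $p_g$ for a long time. By this recursion, an open set
of them eventually reaches $O$ with $\tau_g<1$. By (E2), $\mu$ visits $O$. This contradicts
$\mu\in\cN(g)$, since $P(g)=0$. \qed

\section{Random perturbations}\label{s.random}

\subsection{States follow the Markov chain}
Let $\rho>0$ be small. Take a maximal $\rho$-separated set of points $z\in M$. Take bump functions
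$\chi_z$ equal to $1$ on $B(z,\rho)$, supported in $B(z,2\rho)$, with $i$-th derivatives $O(\rho^{-i})$.
Choose amplitudes $A_z\in\{\rho^2,\rho^5\}$. The \emph{labels} $\omega_z$ are independent and uniform in
the unit ball of $T_zM$, and are extended to $B(z,2\rho)$ by radial parallel transport. Given a map
$g_*$, which may depend on $\rho$, define
\[
g_\omega(y)=\exp_{u}\Big(\sum_zA_z\chi_z(u)\,\omega_z\Big),\qquad u=g_*(y).
\]
We assume that $g_\omega\wto f$ as $\rho\to0$, uniformly in $\omega$.

The step from $y$ to $g_\omega(y)$ reads only labels within $3\rho$ of $g_\omega(y)$. Its \emph{main
label} is the first $z$ with $u\in B(z,\rho)$. Given all other labels, $g_\omega(y)$ is distributed on
a nearly round ball of radius $A_z$, with density constant up to a factor $1+o(1)$. The \emph{Markov
chain} uses a new independent $\omega$ at each step. Let $\mathbb A$ be the measure on its paths when the
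initial point has Lebesgue distribution. For a set $\Pi$ of sequences, $\Pi^\delta$ is its
$\delta$-neighborhood in the uniform distance.

\begin{proposition}\label{p.core}
For $c>0$ there are $K,c'>0$, depending only on $c$ and $\cU$, with the following property. Put
$P=P(f)$ and $n=\lceil K\log(1/\rho)\rceil$. Let $\Pi=\Pi_\rho$ be closed sets of sequences
$(y_0,\dots,y_{n-1})$ with $\mathbb A(\Pi^{2\rho^5})\le Ce^{(P-c)n}$. Then for small $\rho$ there is
$\omega$ such that
\begin{equation}\label{e.core}
\sum_{y\in Y}e^{-S_n\log J_f(y)}\le e^{(P-c')n}
\end{equation}
whenever $Y$ is $n$-separated for $g_\omega$, has orbits in $\Pi^{\rho^5}$, and $g_\omega^nY$ is stable.
If $P=0$, then
\[
\sup_{\nu\in\cG(g_\omega)}\nu\{y:(y_0,\dots,y_{n-1})\in\Pi\}\longrightarrow0\qquad(\rho\to0).
\]
\end{proposition}

\begin{proof}
Call $e^{-S_n\log J_f(y)}$ the \emph{weight} of $y$. By Lemma~\ref{l.sub}, for each $\delta>0$ and all
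small $\rho$,
\begin{equation}\label{e.all}
Q_t(g_\omega,-S_t\log J_f)\le C_\delta e^{(P+\delta)t}\qquad\text{for all $t$ and $\omega$.}
\end{equation}
Put $K=1+60d/c$ and $\ell=\lfloor\log(1/\rho)/(2\log L)\rfloor$. We may assume $L\ge e$, so $\ell\le n$.
Fix $c'\le c/2$ with $c'n\le\lambda\ell/2$. Let $n'$ be a fixed multiple of $n$ with
$6re^{-\gamma n'}L^n\le\rho^6$, and put $n''=n+n'$. The numbers $\delta,\theta>0$ below are small compared
with these constants. Suppose that $Y$ violates~\eqref{e.core} for some $\omega$, and let $\Sigma$ be its
total weight.

\smallskip
\noindent\emph{Step 1: close returns have small weight.}
Fix $s\le n$ and $s<t\le n''$, and consider the $y\in Y$ with $d(y_s,y_t)\le8\rho$. Choose an interval
$[v_0,v_0+\ell]\subset[0,n]$ containing $s$. For $v$ in this interval,
$d(y_v,y_{v+t-s})\le8\rho^{1/2}$. Iterating this, $y_v$ is within $8(\ell+1)\rho^{1/2}$ of $y_{v'}$ for some
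$v'>v_0+\ell$ which does not depend on $y$.

Group these points into classes as in Lemma~\ref{l.sub}, using the segment $[v_0+\ell,n]$. Orbits of one
class stay $2r$-close from time $v_0+\ell$ on, and therefore $3r$-close from time $v_0$ on. So at time
$v_0$ each class is a union of $C_0$ stable sets. By (D4) the interval contributes a factor at most
$Ce^{-\lambda\ell}$ to each weight. Applying~\eqref{e.all} before and after the interval, the total weight
of these points is at most $C_\delta e^{(P+\delta)n-\lambda\ell}$. The same bound holds for the points with
$y_s$ within $8\rho$ of a given point of $M$, since their orbits nearly coincide on the interval.

Call an $m$-tuple $(y^1,\dots,y^m)$ \emph{fresh} if $d(y^i_s,y^j_t)>8\rho$ whenever $(i,s)\ne(j,t)$,
$s\le n$ and $t\le n''$. There are $O(m^2n^2)$ such conditions, and $\Sigma\ge e^{Pn-\lambda\ell/2}$. So for
fixed $m$ and small $\rho$, the fresh tuples in $Y^m$ have product weight at least $\Sigma^m/2$.

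\smallskip
\noindent\emph{Step 2: from points to volume.}
A \emph{target} consists of points $\xi_0,\dots,\xi_{n'}$ of a fixed finite $r$-dense set, a radius
$R=e^{-i}$ with $i\le Cn'$, a point $x''$ of a fixed $R/10$-net, and an integer $|\sigma|\le Cn'$. There are at
most $e^{Cn'}$ targets. A target defines the set
\[
X(\omega)=\{z:\ d(z_t,\xi_t)\le3r\text{ for }t\le n',\ \ d(z_{n'},x'')\le R,\ \ S_{n'}\log J_f(z)\ge\sigma\},
\]
where orbits are those of $g_\omega$. By (D3) and~\eqref{e.weak}, $X(\omega)$ meets each small flat $F$-disk
in volume at most $CR^ke^{-\sigma+\theta n'}$. Hence, for any fixed $\omega^0$, varying only the main label of
a step makes that step land in $X(\omega^0)$ with probability at most
\[
\varpi=C\rho^{-5d}R^ke^{-\sigma+\theta n'}.
\]

Pick $x\in g_\omega^nY$. Choose the target so that $\xi_t$ and $x''$ approximate the orbit of $x$, so that
$R/\prod_{t<n'}\kappa(x_t)\in[4r,12r]$, and so that $\sigma=\lfloor S_{n'}\log J_f(x)-\theta n'\rfloor$.

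Let $y\in Y$, and consider parallel flat $F$-disks passing within $\rho^6/C$ of $y$. Each meets the local
stable manifold of $y$ at a point $y'$ with $d(y,y')\le\rho^6/2$. By (D1), $d(y'_{n''},x_{n'})\le R/4$. Keep
the part of the disk which $g_\omega^{n''}$ maps onto the $F$-disk of radius $R/4$ around $y'_{n''}$. By (D1),
its image has radius at most $3re^{-\gamma n'}$ at the times from $n$ to $n''$, and at most $\rho^6/2$ at
earlier times.

The union of these parts is the \emph{tube} of $y$. Its orbits stay within $\rho^6$ of that of $y$ up to time
$n''$. At time $n+t$ they are within $re^{-\gamma t}+\rho^6$ of $x_t$, so they belong to $X(\omega)$ at time $n$.
Different tubes are disjoint. By~\eqref{e.weak} and Fubini's theorem, the tube of $y$ has volume at least
\[
\varpi\,\rho^{11d}e^{-C\theta n'}e^{-S_n\log J_f(y)} .
\]

Let $\Omega(\omega)\subset M^m$ be the set of tuples which are fresh with $7\rho$ in place of $8\rho$, have
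orbits in $\Pi^{2\rho^5}$, and lie in $X(\omega)$ at time $n$. We have shown that, for some target,
\begin{equation}\label{e.low}
\operatorname{vol}\Omega(\omega)\ge\tfrac12\big(\varpi\rho^{11d}e^{-C\theta n'}e^{(P-c/2)n}\big)^m .
\end{equation}

\smallskip
\noindent\emph{Step 3: the expected volume.}
Fix a target and a tuple of initial points. If the tuple lies in $\Omega(\omega)$, its first $mn$ steps read
pairwise disjoint sets of labels. Moreover, the main labels $z_1,\dots,z_m$ of the $n$-th steps are not read
again up to time $n''$.

Fix the possible values $z_1,\dots,z_m$, and let $\omega^0$ be $\omega$ with these labels set to zero. Consider
the following event, stated for $g_{\omega^0}$: the first $mn$ steps read disjoint sets of labels, the
$n$-th steps have main labels $z_i$, and the paths up to time $n-1$ lie in $\Pi^{2\rho^5}$. It depends only
on the other labels. On it, the paths of $g_\omega$ and $g_{\omega^0}$ agree up to time $n-1$. Membership in
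$\Omega(\omega)$ implies this event for the appropriate $z_i$, and also implies $y^i_n\in X(\omega^0)$ for all
$i$. Given the other labels, the latter has probability at most $\varpi^m$.

These events are disjoint for different choices of the $z_i$. As long as no label is read twice, the $m$
paths have the law of $m$ independent Markov chains. Summing over the $z_i$ and integrating over the initial
points, we get
\[
\mathbb E\operatorname{vol}\Omega(\omega)\le\big(\varpi\,\mathbb A(\Pi^{2\rho^5})\big)^m
\le\big(C\varpi e^{(P-c)n}\big)^m .
\]
By Markov's inequality, \eqref{e.low} has probability at most
$2(C\rho^{-11d}e^{C\theta n'-cn/2})^m\le2e^{-cmn/4}$. Choose $m$ so large that this beats the number of
targets. Then~\eqref{e.core} holds for some $\omega$.

\smallskip
\noindent\emph{Step 4: states.}
Let $P=0$. Let $\chi\colon M\to[0,1]$ be continuous, equal to $1$ on points with orbit in $\Pi$, and zero on
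points with orbit outside $\Pi^{\rho^5}$. By~\eqref{e.core} and~\eqref{e.all}, the function
$-S_n\log J_f+c'n\chi$ becomes a test after subtracting $o(n)$. Hence, by~\eqref{e.weak},
\[
h^s_{g_\omega}(\nu)\le\lambda_{g_\omega}(\nu)-c'\int\chi\,d\nu+o(1).
\]
For a state this gives $\int\chi\,d\nu=o(1)$.
\end{proof}

\subsection{Proof of Proposition~\ref{p.generic}}
Let $f$ be $C^2$ generic. Then $f$ is a continuity point, for the $C^2$ topology, of $P$ and of the countably
many families $\cG_Z$. Take $g_*=f$ and all $A_z=\rho^5$, so that $g_\omega\to f$ in the $C^2$ topology.

If $P(f)>0$, apply Proposition~\ref{p.core} with $c=P(f)$ to the set of all sequences. It gives
$P(g_\omega)\le P(f)-c'+o(1)$, contrary to continuity. So $P(f)=0$.

Now let $\nu$ and $G$ be as in the statement, with $f$ in place of $g$. Put
$\lambda_G=\int\log|\det Df|_G|\,d\nu$, and suppose that $h_\nu(f)<\lambda_G-4c$ for some $c>0$. Choose a small
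neighborhood $Z$ of $\supp\nu$ on which the $G$ cone is invariant. By Katok's entropy formula~\cite{K} and
Birkhoff's theorem, for small $\delta$ and large $N$ there is an open set $X$ with $\nu(X)>1-\delta$ and the
following two properties. Its closure is covered by $e^{N(h_\nu+c)}$ dynamical balls of length $N$ and a fixed
small radius. Segments of length $N$ starting there have Jacobian at least $e^{N(\lambda_G-c)}$ along the $G$
cone.

Let $\Pi$ consist of the sequences in $Z$ with at least $(1-2\delta)n$ terms in $\overline X$. Consider a path
of the Markov chain in $\Pi^{2\rho^5}$. For some residue modulo $N$, all but a proportion $3\delta$ of its blocks
of length $N$ start near $\overline X$. So these paths have at most $C2^{n/N}e^{n(h_\nu+c+C\delta)}$ itineraries
at the chosen radius. Fix the noise and foliate by flat disks in the $G$ cone. By (D3), the initial points with
a given itinerary have volume at most $Ce^{-n(\lambda_G-2c-C\delta)}$. Thus
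$\mathbb A(\Pi^{2\rho^5})\le Ce^{-cn/2}$.

By Proposition~\ref{p.core}, states of $g_\omega$ give mass $o(1)$ to the orbits in $\Pi$. But by continuity
there are states in $\cG_Z(g_\omega)$ converging to $\nu$. They give mass more than $1-\delta$ to $X$, hence mass
at least $1/2$ to the orbits in $\Pi$. This contradiction ends the proof. \qed

\section{Changing the Lyapunov exponents}\label{s.exp}

Throughout this section $P(f)=0$, $Z\subset V$ is compact and $\Lambda'=\Inv_fZ$. The set $\cG_Z(f)$ is compact,
and its elements do not charge periodic points. The following lemma is proved in Appendix~\ref{a.castle}.

\begin{lemma}\label{l.castle}
Given $n$ and $\theta>0$, there are open sets $B_m$, $n<m\le2n+1$, such that the sets $f^t(\overline{B_m})$,
$0\le t<m$, are pairwise disjoint, and $\sum_mm\,\nu(B_m)>1-\theta$ for all $\nu\in\cG_Z(f)$.
\end{lemma}

We call this a \emph{castle} with base $B=\bigcup B_m$. A \emph{passage} is an orbit segment of length $m$
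starting in $B_m$.

\subsection{Inserting linear models}\label{ss.insert}
Let $H\subset F$ be a sum of blocks. A \emph{model} at $x\in\Lambda'\cap\overline{B_m}$ consists of
diffeomorphisms $\beta_t$ of $T_{f^tx}M$, $0\le t<m$, and a continuous \emph{score} $s$ with compact support in
the open unit ball of $T_xM$. We require that $\beta_t$:
\begin{itemize}
\item is compactly supported in the image of that ball under $Df^t$;
\item preserves each affine subspace parallel to $H$, and the volume on it;
\item satisfies $\|D\beta_t-\Id\|\le\vep/C$.
\end{itemize}
The map of the model is $Df\circ\beta_{m-1}\circ\dots\circ Df\circ\beta_0$. In continuous frames adapted to the
splitting, a model at $x$ gives models at nearby points. Suppose that a model is assigned to each $x$, obtained
in this way from finitely many. Suppose also that every score has mean at least $s_0>0$ on the unit ball.

\begin{lemma}\label{l.insert}
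Let $w\ge0$ be continuous with compact support in $B$. There are maps $g_j$ as in Subsection~\ref{ss.pert} and
uniformly bounded functions $s_j$, vanishing outside $B$, such that the following hold on $\Inv_{g_j}Z$, up to
errors $o(1)$.
\begin{itemize}
\item[(a)] Along a passage starting at $y$, either the derivatives of $g_j$ are those of a model along the orbit
of a point with score $s_j(y)$, or they are those of $f$ and $s_j(y)=0$. Outside passages they are those of $f$.
\item[(b)] Every sum of consecutive blocks that contains $H$ is the same for $g_j$ and for $f$.
\item[(c)] $\int ws_j\,d\nu\ge2^{-d-1}s_0\int w\,d\nu$ for all $\nu\in\cG_Z(g_j)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\sigma=\sigma(\rho)\ge\rho^{1/2}$ tend to zero so slowly that all bi-infinite $C\rho^2$-pseudo-orbits in $Z$
stay within $\sigma/4$ of $\Lambda'$. Take a maximal family of disjoint balls of radius $\rho^3$ in $M$. It fills a
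proportion at least $2^{-d}-o(1)$ of any ball of radius $\rho^2$. Keep the balls which lie in some $B_m$ and within
$\sigma$ of $\Lambda'$.

To such a ball, with center $x'$, attach the model at a nearest point $x\in\Lambda'\cap\overline{B_m}$, and
identify the tangent spaces at $x$ and $x'$ by parallel transport. Transport $\beta_t$ to the $t$-th iterate of the
ball by the chart
\[
v\longmapsto f^t\big(\exp_{x'}(\rho^3(Df^t_x)^{-1}v)\big).
\]
The derivative of this chart is $\rho^3$ times an isometry, up to a relative error $o(1)$. The supports are
disjoint, so the transported maps define one diffeomorphism $\beta$. Put $g_*=f\circ\beta$. Transport the scores
in the same way to get a function $s_\rho$.

Use amplitude $\rho^2$ for labels whose bump meets $\overline B$, and $\rho^5$ for the others. The noise is
$O(\rho)$ in the $C^1$ topology. Inside a passage it moves points by $O(\rho^5)$, which is negligible at the scale
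$\rho^3$. This gives (a) for every $g_\omega$.

Near the attracting set, up to $o(1)$, the derivative of $g_\omega$ preserves each sum of bundles of $f$ that
contains $H$, and has the same Jacobian on it as $Df$. The invariant cones persist because $\vep$ is small, and an
almost invariant plane field in such a cone is close to the invariant bundle. This gives (b). Applied to $F$, it
gives~\eqref{e.weak}, uniformly in $\omega$.

Let $\tilde w$ be $w$ times a cutoff at scale $\sigma$, equal to $1$ within $\sigma/3$ of $\Lambda'$ and to $0$ beyond
$\sigma/2$. Put
\[
\xi(y,y')=\tilde w(g_*y)\big(s_\rho(y')-2^{-d-1}s_0\big).
\]
If $\tilde w(g_*y)\ne0$, the next point of the Markov chain is a mixture of nearly uniform distributions on balls of
radius $\rho^2$. So $\xi$ has nonnegative conditional mean at each step. It is bounded, and changes by $o(1)$ when
its arguments move by $2\rho^5$. Given $\theta'>0$, let $\Pi$ consist of the sequences along which the average of
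$\xi$ is at most $-\theta'$. By Azuma's inequality $\mathbb A(\Pi^{2\rho^5})$ is exponentially small in the length, at
a rate independent of $\rho$. Proposition~\ref{p.core} gives $\omega$ with
$\int\xi(y,g_\omega y)\,d\nu\ge-\theta'-o(1)$ for all states. Let $\theta'\to0$ slowly with $\rho$ to obtain (c).
\end{proof}

\subsection{Proof of Proposition~\ref{p.drift}}
Put $G=F_1\oplus\dots\oplus F_{b-1}$ and $H=G\oplus F_b$. Let $\pi$ be the projection on $G$ along the other bundles
of $f$. In the model we take $\beta_t=\Id$ for $t>0$. In an adapted frame, $\beta_0$ rotates a coordinate plane,
spanned by one vector of $G$ and one of $F_b$, by a small angle which depends on the distance to the origin and
vanishes far from it. The score is $s=-\log\det(\pi\circ D\beta_0|_G)$.

This determinant is not constant. It has mean $1$, since on each subspace parallel to $G$ it is the Jacobian of a
compactly supported diffeomorphism. By Jensen's inequality $s$ has mean at least some $s_0>0$, which depends only on
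$\vep$ and on the splitting over $\Inv_fV$.

Take a castle, and $0\le w\le1$ with $\sum_m m\int_{B_m}w\,d\nu>1-\theta$ for all $\nu\in\cG_Z(f)$. Apply
Lemma~\ref{l.insert}, and let $\nu_j\to\nu$. By (b), the sum of the exponents on $H$ converges to that of $\nu$.

Measure volume on the bundle $G$ of $g_j$ through $\pi$. Outside $B$ the Jacobian is that of $f$, up to $o(1)$. A
point of $B$ is preceded by $n$ unperturbed steps. So there the bundles $G$ of $g_j$ and of $f$ are
$(Ce^{-\gamma' n}+o(1))$-close, where $\gamma'>0$ is a rate of domination. Hence the sum of the exponents on $G$
decreases by at least
\[
\int s_j\,d\nu_j-Ce^{-\gamma'n}\nu_j(B)-o(1)\ \ge\ \frac{2^{-d-1}s_0(1-\theta)}{2n+1}-\frac{Ce^{-\gamma'n}}n-C\theta-o(1).
\]
Choose $n$ large and then $\theta$ small. The right side is then bounded below by a positive constant independent of
$Z$. The sum of the exponents on $F_b$ increases by this amount. \qed

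\subsection{Proof of Proposition~\ref{p.equal}}
Here $H$ is a single block, of dimension $e\ge2$. We begin with a linear lemma in the manner of~\cite{BV}.

\begin{lemma}\label{l.swap}
For each $\vep'>0$ there are $N_0,\eta_0$ with the following property. Consider a $j$-weak segment, a subspace
$X\subset H$ of dimension $j$ at its start, and a subspace $X'\subset H$ of codimension $j$ at its end. One can insert
along the segment elements of $SL(H)$, $\vep'$-close to the identity, so that the image of $X$ meets $X'$ nontrivially.
\end{lemma}

\begin{proof}
Let $A$ be the product along the segment and $N$ its length. We have $\mathbf m(A|_X)\le\sigma_j$ and
$\|A|_{A^{-1}X'}\|\ge\sigma_{j+1}$. So there are unit vectors $u\in X$ and $v\in A^{-1}X'$ with
$\|Av\|\ge e^{-\eta_0N}\|Au\|$. Put $\alpha=\vep'/C$. If the iterates of $u$ and $v$ make an angle less than $\alpha$ at
some time, one rotation suffices. Otherwise first turn $u$ towards $u+\alpha v$. Then, at each step, multiply the
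$v$-component by $1+\alpha^2$ and divide the $u$-component by the same factor. With $\eta_0=\log(1+\alpha^2)$ and $N_0$
large, the final vector makes an angle $O(\alpha)$ with $Av$. A last rotation finishes the proof.
\end{proof}

Each inserted map $R$ can be realized by a diffeomorphism which is supported in a given ball, acts as $R$ on $H$ and as
the identity on the other bundles in the half ball, and preserves volume on the parallels of $H$. One takes the time-one
map of a cut-off divergence free field. Its derivative is $C\vep'$-close to the identity. This fixes $\vep'$, and hence
$N_0$ and $\eta_0$.

\smallskip
\noindent\emph{Choice of constants.}
By compactness there are $N_1$ and $\zeta>0$ such that, for each $j$, every $\nu\in\cG_Z(f)$ gives mass more than $\zeta$
to the starting points of $j$-weak segments of length at most $N_1$. From now on only these segments are used. An integer
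$q$, depending on $N_1$, is fixed below.

Let $\Delta_*$ be the maximum of $\Delta_H$ on $\cG_Z(f)$, and let $\theta>0$ be small. By subadditivity and compactness
there is $N_2$ such that $\varphi=\frac1{N_2}\Delta(Df^{N_2}|_H)$ satisfies $\int\varphi\,d\nu\le\Delta_*+\theta$ on
$\cG_Z(f)$. Extend $\varphi\ge0$ continuously. Every segment in $\Lambda'$ satisfies
$\Delta(Df^t|_H)\le S_t\varphi+C(N_2)$.

Call a segment of length $m$ \emph{rich} if each subinterval of length $\lceil\theta m\rceil$ contains $q$ disjoint $j$-weak
segments, for every $j$. Almost every ergodic component of a state is a state, and so charges the starting points of weak
segments. By compactness, for $t_0$ large, the open set of points whose next $t_0$ iterates contain $q$ disjoint $j$-weak
segments for every $j$ has mass more than $1-\theta^2$, for all $\nu\in\cG_Z(f)$. If $m$ is large, a segment which is not
rich has at least $\theta m/2$ points outside this set. So, shrinking the base of a tall castle, we may assume that all
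passages from $\Lambda'\cap\overline B$ are rich, and that the castle still has mass more than $1-C\theta$. We take $n$ so
large that additive constants are less than $\theta n$. Below, $C$ does not depend on $\theta$.

\smallskip
\noindent\emph{The model.}
Fix $x\in\Lambda'\cap\overline{B_m}$, and put $\Sigma=S_m\varphi(x)$ and $c=1/(8e^3)$. We construct a model whose score takes
values in $[0,1]$ and has mean at least $1/2$, such that the derivative $\mathcal D(v)$ of its map on $H$ satisfies
\begin{equation}\label{e.model}
\Delta(\mathcal D(v))\le\big(1-c\,s(v)\big)\Sigma+C\theta m .
\end{equation}
If $\Delta(Df^m|_H)\le(1-c)\Sigma$, no perturbation is needed. Otherwise some $j$ has
$\gap_j(Df^m|_H)\ge\Sigma/(2e^3)$.

Write $Df^m|_H=A'A$, cutting at time $t$. The difference $\gap_j(A)-\gap_j(A')$ changes sign as $t$ goes from $0$ to $m$, and
has bounded increments. Choose $t$ where it is bounded. The numbers $\delta_i=\ell_i(A)+\ell_i(A')-\ell_i(A'A)$ are
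nonnegative, with $\delta_0=\delta_e=0$. Their sum is
\[
\Delta(A)+\Delta(A')-\Delta(A'A)\le c\Sigma+C\theta m .
\]
Since $\gap_j=2\ell_j-\ell_{j-1}-\ell_{j+1}$, we have
\[
\gap_j(A'A)\le\gap_j(A)+\gap_j(A')+\delta_{j-1}+\delta_{j+1}.
\]
Therefore both gaps on the right are at least $c\Sigma-C\theta m$.

Remove an interval of length $\lceil\theta m\rceil$ containing $t$, and now let $A$ and $A'$ be the products before and after
it. The bounds on the gaps persist. We perturb only inside the interval, so $\mathcal D=A'RA$ with
$\|R^{\pm1}\|\le e^{C\theta m}$. Thus $\Delta(\mathcal D)\le\Sigma+C\theta m$ in all cases.

Let $X$ be the image under $A$ of its $j$ most expanded singular directions. Let $X'$ be the span of the $e-j$ least expanded
singular directions of $A'$. Up to relative errors $e^{-\gap_j}$, the map $\wedge^jA$ has image $\wedge^jX$, and $\wedge^jA'$
vanishes on the $j$-planes which meet $X'$. So if $RX$ meets $X'$, then
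\[
\ell_j(\mathcal D)\le\ell_j(A)+\ell_j(A')-c\Sigma+C\theta m .
\]
Consequently $\Delta(\mathcal D)<(1-c)\Sigma+C\theta m$. Call $v$ \emph{successful} if this open condition holds.

We use $q$ disjoint $j$-weak segments of the interval, in chronological order. Suppose the first few have been used, and a
compact set of successful points has been set aside. At the start of the next segment, cover half of the volume of the image of
the remaining points by disjoint small balls which avoid the image of that compact set. At the center of each ball apply
Lemma~\ref{l.swap} to the current image of $X$ and the preimage of $X'$. Realize the inserted maps in round balls inside the
iterates of the chosen ball. They all act linearly on a concentric ball of relative radius $C^{-N_1}$. If the chosen balls are
small enough, all points of these concentric balls are successful, and we set them aside too. Earlier successes are unaffected.

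Each stage thus removes a proportion of the remaining volume which depends only on $N_1$. We fix $q$ so that more than half of the
unit ball is successful at the end. Let $s$ be a bump function supported in the successful set. This proves~\eqref{e.model}. The
inequality persists, with a larger $C$, for the induced models at nearby points, so finitely many models suffice.

\smallskip
\noindent\emph{Conclusion.}
Choose $w$ with compact support in $B$, with $0\le w\le S_m\varphi$ on $B_m$, and with
$\int w\,d\nu\ge\int\varphi\,d\nu-C\theta$ on $\cG_Z(f)$. Apply Lemma~\ref{l.insert}, and let $\nu_j\in\cG_Z(g_j)$ converge to
$\nu$. Cut typical orbits into passages and remaining steps. The latter have frequency at most $C\theta$. By subadditivity,
\eqref{e.model} and Lemma~\ref{l.insert},
\begin{align*}
\Delta_H(g_j,\nu_j)&\le\int\varphi\,d\nu_j-c\int ws_j\,d\nu_j+C\theta+o(1)\\
&\le(1-2^{-d-2}c)\int\varphi\,d\nu+C\theta+o(1).
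\end{align*}
This is the required inequality, with $c_0=2^{-d-5}d^{-3}$, once $\theta$ is small.

Finally, at most $q(N_1+1)$ steps of each passage are modified. For $n$ large, the segments of length $N_1$ which meet such a step
have frequency less than $\zeta/2$. On all other segments $Dg_j|_H$ converges to $Df|_H$. Hence $g_j$ is weak on $Z$ for large $j$.
\qed

\appendix
\section{Proof of Lemma~\ref{l.castle}}\label{a.castle}

We first obtain sets with small boundary, following the idea of~\cite{L}. Embed $M$ in a Euclidean space and consider polynomials
of degree at most $d+1$. Fix $d+1$ distinct times. For a nonperiodic point $y$, vanishing at the corresponding iterates of $y$
imposes $d+1$ independent linear conditions. They depend in a locally Lipschitz way on $y$, which ranges in a space of dimension
$d$. So the zero set of almost every polynomial meets each nonperiodic orbit at most $d$ times. By Poincar\'e recurrence, it is null
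for every measure which does not charge periodic points. Perturbing the equations of spheres, we get a basis of open sets whose
boundaries are null for all $\nu\in\cG_Z(f)$.

By compactness of $\cG_Z(f)$, there is a compact set $K$, without points of period at most $n$, such that
$\nu(K)>1-\theta/(10n)$ for all these measures. Cover $K$ by basis sets $O_1,\dots,O_l$, each disjoint from its first $n$ iterates.
Start with $O_1$. At stage $i$, add the points of $O_i$ which are not within $n$ forward or backward iterates of a point already
chosen. The resulting set $B'$ has null boundary and is disjoint from its first $n$ iterates. Every point of $K$ is within $n$
iterates of $B'$.

Let $B'_m\subset B'$ be the set with first return time $m$. If $m>2n+1$, the iterates of $B'_m$ at times $n+1,\dots,m-n-1$ lie outside
$K$. So the columns with $m>2n+1$, together with the orbits that miss $B'$, have mass at most $(2n+2)\nu(M\setminus K)<\theta/2$.
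The sets $B'_m$ have null boundaries. By compactness of $\cG_Z(f)$ once more, we may choose open sets $B_m$ with closures in their
interiors, losing mass less than $\theta/2$. \qed

\end{document}
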